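# The approximation threshold of node-weighted Steiner tree and forest is ln k

Claude

*Autonomous unpublished manuscript*

**Abstract.** Node-weighted Steiner tree with k terminals is NP-hard to approximate within (1−ε) ln k. The best known ratio, due to Guha and Khuller in 1999, is (1.35+ε) ln k. We close this gap with a deterministic (ln k + 2)-approximation. It holds relative to the cut LP and extends to Steiner forest and all 0–1 proper functions. The same algorithm has ratio ln Δ + O(ln ln Δ) when non-terminals have degree at most Δ. We also obtain the optimal leading constant for prize-collecting node-weighted Steiner forest and for minimum-weight connected dominating set.

## 1. Introduction

### 1.1 The problems

Let G=(V,E) be an undirected graph with n nodes and nonnegative rational node weights w. Write N(S) for the set of nodes outside S with a neighbor in S, and N[v] for the closed neighborhood of v.

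Let R⊆V be a set of k≥2 terminals. A function f: 2^R→{0,1}, given by an oracle, is *proper* [GW] if

- f(∅)=0,
- f(A)=f(R∖A) for all A, and
- f(A∪B) ≤ max{f(A),f(B)} for disjoint A and B.

Call S⊆V *active* if f(S∩R)=1. We seek a minimum-weight set X⊇R such that no component of G[X] is active. We assume that X=V is feasible.

*Steiner tree* is the case where f(A)=1 for all ∅≠A≠R. *Steiner forest* is the case where f(A)=1 exactly when A separates one of the given demand pairs. Every solution contains R, so we assume w(R)=0. Edge weights can be included by subdividing edges.

The cut relaxation is

$$L=\min\Big\{\sum_v w(v)x_v \;:\; x\ge0,\ \ x(N(S))\ge1\text{ for every active }S\Big\}.$$

A *connected dominating set* (CDS) is a set X such that G[X] is connected and X∪N(X)=V.

### 1.2 Previous results

Klein and Ravi [KR] gave a 2 ln k approximation for these Steiner problems. Guha and Khuller [GK99] obtained (1.35+ε) ln k for Steiner tree, about 1.61 ln k for proper functions, and (1.35+ε) ln n for weighted CDS. They reached leading constant 1 for Steiner tree with unit weights.

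Bateni, Hajiaghayi and Liaghat [BHL] gave an LP-relative ratio 2H(2h) for prize-collecting Steiner forest with h pairs, where H is the harmonic function. Zhou et al. [Z+] gave ratio 2H(Δ) for weighted CDS with maximum degree Δ.

To my knowledge these are the best previous bounds. Recent work [KLLY] gives new logarithmic algorithms but does not improve the leading constant.

Set cover with N elements is NP-hard to approximate within (1−ε) ln N [F, DS]. With sets of size at most B, it is NP-hard within ln B − O(ln ln B) [T]. Both bounds transfer to node-weighted Steiner tree: take the set–element incidence graph, add a root adjacent to all sets, and make the root and the elements terminals.

CDS is NP-hard to approximate within ln Δ − O(ln ln Δ) [CC]. It has no (1−ε) ln n approximation unless NP ⊆ DTIME(n^{O(log log n)}) [GK98, CC].

### 1.3 New results

**Theorem 1.** Let f be proper, and let Δ≥1 bound the degrees of the non-terminals. A deterministic polynomial-time algorithm finds a feasible set of weight at most

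$$\min\{\ln k+2,\ \ \ln\Delta+2\ln(2+\ln\Delta)+6\}\cdot L.$$

**Theorem 2.** Weighted CDS in graphs of maximum degree Δ has a deterministic polynomial-time approximation with ratio

$$\min\{\ln n+2,\ \ \ln\Delta+\ln(2+\ln\Delta)+5\}.$$

By the hardness results above, the leading constant is optimal in all four bounds. The two degree bounds are optimal up to an additive O(ln ln Δ). I do not claim that the lower-order terms are optimal.

Section 5 derives three further results:

- Proper functions admit ratio ln k − ln ln k + 7. Up to the additive constant, this equals the greedy bound for unweighted set cover [S].
- Prize-collecting Steiner forest admits ratio ln k + 3.
- The worst-case integrality gap of the cut LP is (1+o(1)) ln k.

### 1.4 The idea

Our approach resembles the method of Dvořák, Henzinger and Williamson [DHW] for submodular maximization under viability constraints. Their greedy algorithm buys bundles, priced together with the paths that make them usable. Their analysis cuts a tree spanning the optimum into bundles, each with an overhead of one connecting path. Amortizing that overhead over large bundles makes the guarantee approach the one for plain coverage.

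Our bundles are spiders in the sense of [KR]. Their overhead is that joining j components reduces the number of components by only j−1. This causes the factor 2 in [KR]. Like [DHW], we separate a coverage term from one overhead per bundle. The new step is to amortize the overhead *over the prices paid during the run*, so that bundles need not be large.

When no bundle has ratio at most ρ, we prove an inequality of the form

$$\text{number of components}\ \le\ \mathrm{OPT}/\rho+\text{overhead}(\rho),\qquad \int_0^\infty\text{overhead}(\rho)\,d\rho\le 2\,\mathrm{OPT}.$$

At a single price the two terms may be comparable. Over the whole run, only the first produces a logarithm.

Section 2 carries this out for CDS, where the argument is shortest. For Steiner problems we also use moat growing and reverse deletion [AKR, GW], with a node count in the spirit of [CEV]. Paying for a purchase by a drop in a potential is the relative greedy principle [Ze], applied to edge-weighted Steiner forest in [A+, GT].

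We use two elementary identities, valid for c≥0 and m≥1:

$$\int_0^\infty\big(\min\{m,c/\rho\}-1\big)^+d\rho=c\ln m,\qquad \int_0^{2c}\min\{m,c/\rho\}\,d\rho=c\,(1+\ln 2m).\tag{1}$$

## 2. Connected dominating set

Let G be connected with n≥2. As in [GK98], the *pieces* of X⊆V are the components of G[X] and the singletons {u} with u∉X∪N(X). Let p(X) be their number. Then p(∅)=n, and p(X)=1 exactly when X is a CDS.

A node v *touches* a piece C if C∩N[v]≠∅. Every node touches some piece. If Q is a nonempty connected set whose nodes touch j pieces in total, then

$$p(X\cup Q)=p(X)-j+1,$$

because the touched pieces are replaced by the one component containing Q.

Put d(v,C)=0 if v touches C. Otherwise let d(v,C) be the least weight of a neighbor of v that touches C, or ∞ if there is none. A *bundle* is a node v with a set J of at least two pieces. Its *ratio* is

$$\frac{w(v)+\sum_{C\in J}d(v,C)}{|J|-1}.$$

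**Algorithm.** Start with X=∅. While p(X)>1, take a bundle of minimum ratio. Add to X its node v and the neighbors realizing the values d(v,C).

The best bundle at v is found by sorting the values d(v,C) and trying all prefixes. A bundle of finite ratio exists: since G is connected, either some node touches two pieces or some adjacent nodes touch different pieces. Each step reduces p by at least |J|−1.

Let O be an optimal CDS. For ρ>0, call v∈O *heavy* if w(v)>ρ/2 and *light* otherwise. Let O_ρ be the set of heavy nodes.

**Lemma 3.** Suppose p(X)≥2 and every bundle has ratio greater than ρ. Then

$$p(X)\le |O_\rho|+w(O)/\rho.\tag{2}$$

Moreover, for 0<ε≤1/2,

$$p(X)\le |O_\rho|+\frac1{1-\varepsilon}\Bigg(\sum_{v\in O_\rho}\min\Big\{\Delta,\frac{w(v)}\rho\Big\}+\sum_{\substack{u\in O\\ \varepsilon\rho<w(u)\le\rho/2}}\frac{w(u)}\rho\Bigg).\tag{3}$$

*Proof.* A light node touches exactly one piece, and adjacent light nodes touch the same piece. Otherwise there would be a bundle of ratio at most ρ.

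Every piece is touched by a node of O, because O is dominating. Since G[O] is connected and p(X)≥2, some node is heavy. Root a spanning tree of G[O] at a heavy node.

For heavy v, let J_v be the set of pieces touched by v or by a light child of v. Put m_v=|J_v|−1≥0. Every piece lies in some J_v: if a light node touches it, walk up from that node until the parent is heavy. Hence

$$p(X)\le |O_\rho|+\sum_{v\in O_\rho}m_v.$$

For each piece of J_v that v does not touch, choose a light child touching it. Let U_v be the set of chosen children. Since v touches some piece, |U_v|≤m_v. The hypothesis on ratios gives

$$\rho m_v\le w(v)+w(U_v),\tag{4}$$

which is trivial if m_v=0. The sets {v}∪U_v are disjoint, so summing proves (2).

Next we show m_v≤Δ. Map each piece touched by v to one of its nodes in N[v]. Map each other piece of J_v to its chosen child. A chosen child lies in no piece, since otherwise v would touch the only piece that the child touches. So the map is an injection from J_v into N[v].

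The nodes of U_v with weight at most ερ contribute at most ερm_v to (4). Therefore

$$(1-\varepsilon)m_v\le\min\{\Delta,w(v)/\rho\}+\sum_{u\in U_v:\ w(u)>\varepsilon\rho}w(u)/\rho .$$

Summing proves (3). ∎

**Proof of Theorem 2.** Suppose step i has ratio ρ_i and starts with p_i pieces. Let P(ρ) be the number of pieces at the start of the first step with ratio greater than ρ, or 1 if there is no such step. The output has weight at most

$$\sum_i\rho_i(p_i-p_{i+1})=\int_0^\infty\sum_{i:\rho_i>\rho}(p_i-p_{i+1})\,d\rho\le\int_0^\infty(P(\rho)-1)\,d\rho.$$

Lemma 3 bounds P(ρ) whenever P(ρ)>1. The overhead satisfies ∫₀^∞|O_ρ| dρ=2w(O).

By (2) and P(ρ)≤n,

$$P(\rho)-1\le |O_\rho|+\big(\min\{n,w(O)/\rho\}-1\big)^+.$$

By (1), the approximation ratio is at most ln n+2.

Now integrate (3). A node v contributes w(v)(1+ln 2Δ) to the first sum and w(v) ln(1/(2ε)) to the second. The ratio is thus at most

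$$2+\frac{1+\ln\Delta+\ln(1/\varepsilon)}{1-\varepsilon}.$$

Take λ=2+ln Δ and ε=1/λ. Since ln λ≤λ−1, this is at most ln Δ+ln λ+5. ∎

## 3. The Steiner algorithm

### 3.1 Two facts about proper functions

For disjoint A,B⊆R,

$$f(B)=0\ \Longrightarrow\ f(A\cup B)=f(A).\tag{5}$$

The inequality f(A∪B)≤f(A) is immediate. For the reverse, R∖A is the disjoint union of B and R∖(A∪B), and symmetry applies.

It follows that:

> **Heredity.** If R⊆Y⊆Y′, every active component of G[Y′] contains an active component of G[Y].

It also follows that L≤OPT. If a feasible X misses N(S), then S∩R is a union of terminal sets of components of G[X], so S is inactive.

### 3.2 Description

The algorithm maintains a time ρ, sets R⊆X⊆Z, and loads y_v≤w(v). Initially ρ=0, X=Z=R and y=0. Only X is bought.

- A *core* is an active component of G[X].
- A *moat* is a component of G[Z].
- The *frontier* B is the union of N(M) over all active moats M. It is disjoint from Z.

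Between events, every moat will contain at most one core. By (5), a moat is then active exactly when it contains a core.

Time increases continuously. The load of each frontier node grows at rate **1/2**, however many active moats are adjacent to it.

Call a time *regular* if no event occurs at it. There will be finitely many events, so integrals need only consider regular times. Write X_σ, Z_σ and B_σ for the sets at a regular time σ, and k_σ for the number of active moats at that time.

For any set W, call a component of G[Z_σ∪W] *σ-marked* if it contains a moat that was active at time σ. Let a_σ(W) be the number of σ-marked components. It does not increase when W grows. Define the potential

$$\Phi_\rho(W)=\int_0^\rho a_\sigma(W)\,d\sigma .$$

For an active moat M and v∈N(M), let d(M,v) be the minimum of w(P∖X) over paths P in G[M] from the core of M to a neighbor of v.

Time stops as soon as one of the following events is available at some v∈B. Available events are processed one at a time, in any order.

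1. **Absorption.** If y_v=w(v), add v to Z.

2. **Spider.** Suppose a set J of at least two active moats adjacent to v satisfies
$$w(v)+\sum_{M\in J}d(M,v)\le\rho\,(|J|-1).$$
Add v and the corresponding paths to X, and add v to Z.

3. **Single node.** If w(v)≤Φ_ρ(X)−Φ_ρ(X∪{v}), add v to X and Z.

After each event, repeat the following step while some moat contains two cores A and A′.

> **Repair.** Start with P=Z∖X. Scan its nodes in reverse order of their entry into Z. Delete a node if A and A′ remain connected in G[X∪P] without it. Then add the remaining set P to X.

The algorithm stops when there is no core and returns X, which is then feasible. Event 3 is needed only for the degree bound.

**Running time.** Each event adds a node to Z, and each repair merges components that contain terminals. So there are at most n events and k repairs.

While a core exists, the frontier is nonempty, because no component of G is active. The total load then grows at rate at least 1/2. The algorithm therefore stops at a time T≤2w(V).

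Between events the values d(M,v) are constant, so the next spider event is found by sorting. The potential is computed from at most n+1 stored states. Between events, the potential difference in event 3 grows linearly with an integer slope of at most n.

Scale the weights to integers. Each event time is an integer combination of weights and earlier times, divided by an integer at most n. The times thus have a common denominator at most nⁿ, and the algorithm runs in polynomial time.

### 3.3 The cost of the solution

**Lemma 4.** A repair at time ρ satisfies w(P)≤Φ_ρ(X)−Φ_ρ(X∪P).

*Proof.* Every node of Z∖X entered Z by absorption, so its load equals its weight. Hence

$$w(P)=\tfrac12\int_0^\rho|P\cap B_\sigma|\,d\sigma.$$

It suffices to prove, for each regular σ<ρ, that

$$|P\cap B_\sigma|\le2\big(a_\sigma(X)-a_\sigma(X\cup P)\big).\tag{6}$$

Put Y=Z_σ∪X and Q=P∖Z_σ. Then P∩B_σ⊆Q, so we may assume Q≠∅.

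The cores A and A′ are connected in G[Y∪Q]. Each q∈Q was scanned before every node of Z_σ∖X. At that moment all of Y∪Q was still present, and q was kept. So q separates A from A′ in G[Y∪Q].

Form a graph Γ from G[Y∪Q] by contracting each component of G[Y]. Let b and b′ be the contracted vertices containing A and A′. They are distinct because Q≠∅. Both are σ-marked: by heredity, A and A′ each contain a core from time σ, and that core lay in an active moat.

Fix a b–b′ path in Γ. It contains all of Q, say in the order q_1,…,q_s. No contracted vertex is adjacent to both q_i and q_j with j≥i+2, since that would bypass q_{i+1}. So each contracted vertex has at most two neighbors in Q. For the same reason, the only possible neighbor of b in Q is q_1, and that of b′ is q_s.

Let m be the number of marked vertices in the component of Γ containing b. Every node of Q∩B_σ is adjacent to one of them. Therefore

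$$|Q\cap B_\sigma|\le 2(m-2)+2=2(m-1).$$

Adding P merges these m marked components into one, so a_σ drops by m−1. This proves (6). ∎

**Lemma 5.** At every time ρ of the run,

$$w(X)\le\int_0^\rho(k_\sigma-1)\,d\sigma.$$

*Proof.* We show that the algorithm maintains

$$w(X)+\Phi_\rho(X)\le\int_0^\rho k_\sigma\,d\sigma.\tag{7}$$

Both sides start at zero. While time advances, X⊆Z_ρ, so a_ρ(X)=k_ρ and both sides grow at the same rate. Absorption changes neither side. A single-node event preserves (7) by definition, and a repair does so by Lemma 4.

Consider a spider event and a regular σ<ρ. Just before the event, Z_σ∪X⊆Z. The cores of the moats in J therefore lie in distinct components of G[Z_σ∪X]. These components are σ-marked by heredity.

The purchase joins them, so a_σ drops by at least |J|−1. Thus Φ_ρ drops by at least ρ(|J|−1), which pays for the purchase.

This proves (7). The lemma follows because a_σ(X)≥1 for every regular σ<ρ. ∎

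## 4. Bounding the number of active moats

Fix an optimal LP solution x. It is used only in the analysis. A node v spends total time at most 2w(v) in the frontier, so

$$\int_0^T x(B_\rho)\,d\rho\le2L.\tag{8}$$

The quantity x(B_ρ) plays the role that |O_ρ| played in Section 2.

### 4.1 The bound in terms of k

**Lemma 6.** At every regular time ρ∈(0,T),

$$k_\rho\le L/\rho+x(B_\rho).$$

*Proof.* All sets refer to time ρ. Let M be an active moat with core K. For u∈M, let δ(u) be the minimum of w(P∖X) over paths P in G[M] from K to u, including u. For r≥0 put

$$S_r=\{u\in M:\delta(u)\le r\}.$$

The function δ is zero on K and constant on each component of G[X] inside M. All these components except K are inactive. By (5), S_r is active, so x(N(S_r))≥1.

There are two kinds of nodes in N(S_r).

- A node u∈M lies in N(S_r) only if δ(u)−w(u)≤r<δ(u).
- A node v∉M lies in N(S_r) only if v∈N(M) and d(M,v)≤r.

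Integrating over r∈[0,ρ] gives

$$\rho\le\sum_{u\in M}w(u)x_u+\sum_{v\in N(M)}x_v\,(\rho-d(M,v))^+.\tag{9}$$

We claim that every v∈B satisfies

$$\sum_{M\text{ active}:\ v\in N(M)}(\rho-d(M,v))^+\le w(v)+\rho.\tag{10}$$

This is clear if at most one term is positive. Otherwise, let J be the set of moats with positive terms. Then (10) holds because no spider event is available for v and J.

Sum (9) over the active moats and apply (10). The moats are disjoint from each other and from B. Hence

$$\rho k_\rho\le\sum_{u\in Z}w(u)x_u+\sum_{v\in B}x_v\,(w(v)+\rho)\le L+\rho\,x(B).\qquad∎$$

Since also k_ρ≤k, Lemmas 5 and 6 together with (1) and (8) give

$$w(X)\le\int_0^\infty\big(\min\{k,L/\rho\}-1\big)^+d\rho+\int_0^Tx(B_\rho)\,d\rho\le(\ln k+2)\,L.$$

This is the first bound of Theorem 1.

### 4.2 The bound in terms of Δ

**Lemma 7.** For 0<ε<1 and every regular time ρ∈(0,T),

$$(1-\varepsilon)k_\rho\le\frac1\rho\int_{\varepsilon\rho}^{\rho}x(B_\sigma)\,d\sigma+\sum_{v\in B_\rho}x_v\min\{\Delta,w(v)/\rho\}.$$

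*Proof.* Let σ<ρ be regular. By heredity, each moat M active at time ρ contains a moat M_σ that was active at time σ. Choose one by a fixed rule. Let m_σ(v) be the number of these moats M for which v∈N(M_σ).

A node with m_σ(v)≥1 lies in B_σ. Summing the LP constraints of the sets M_σ therefore gives

$$k_\rho\le\sum_vx_v\,m_\sigma(v)\le x(B_\sigma)+\sum_vx_v\,(m_\sigma(v)-1)^+.\tag{11}$$

Suppose m_σ(v)≥2. Then v has neighbors in two different active moats at time ρ, so v∈B_ρ. In particular v is a non-terminal, and m_σ(v)≤Δ.

Since Z_σ∪X_ρ⊆Z_ρ, the sets M_σ lie in distinct σ-marked components of G[Z_σ∪X_ρ]. Adding v joins m_σ(v) of them. Thus, for every v∈B_ρ,

$$(m_\sigma(v)-1)^+\le a_\sigma(X_\rho)-a_\sigma(X_\rho\cup\{v\}).$$

No single-node event is available at time ρ. Hence, for v∈B_ρ,

$$\int_0^\rho(m_\sigma(v)-1)^+\,d\sigma\le\min\{\Delta\rho,\ w(v)\}.$$

For v∉B_ρ this integral is zero. Now integrate (11) over σ∈[ερ,ρ] and divide by ρ. ∎

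Integrate Lemma 7 over ρ∈(0,T). After exchanging the order of integration, the first term is at most

$$\int_0^Tx(B_\sigma)\int_\sigma^{\sigma/\varepsilon}\frac{d\rho}\rho\,d\sigma\le2L\ln(1/\varepsilon).$$

In the second term, v lies in B_ρ for a set of times of measure at most 2w(v). The function min{Δ,w(v)/ρ} is nonincreasing in ρ, so its integral over that set is at most its integral over (0,2w(v)). By (1), the second term contributes at most (1+ln 2Δ)L. Lemma 5 now gives

$$w(X)\le\frac{1+\ln2\Delta+2\ln(1/\varepsilon)}{1-\varepsilon}\,L.$$

Take λ=2+ln Δ and ε=1/λ. Since λ≥2 and ln λ≤λ−1, the coefficient is at most

$$(\lambda+2\ln\lambda)\Big(1+\frac1{\lambda-1}\Big)\le\lambda+2\ln\lambda+4.$$

This completes the proof of Theorem 1. ∎

## 5. Consequences

### 5.1 Going below ln k

As in [DHW], the greedy guarantee improves when combined with exhaustive search. We solve the last part of the instance exactly, as was done for set cover in [CKW].

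**Theorem 8.** For every proper f and integer 1≤q≤k, a (ln(k/q)+7)-approximation can be found in time 3^q times a polynomial. In particular, q=⌈ln k⌉ gives ratio ln k − ln ln k + 7 in polynomial time.

*Proof.* Stop the algorithm as soon as at most q cores remain and no repair is pending. At all earlier regular times, k_ρ>q. Lemma 6 gives two bounds at these times.

- For ρ≥2L/q we have L/ρ≤k_ρ/2, so k_ρ≤2x(B_ρ).
- For smaller ρ we have k_ρ≤min{k,L/ρ}+x(B_ρ).

By Lemma 5 and (8),

$$w(X)\le\big(1+\ln(2k/q)\big)L+4L\le(\ln(k/q)+6)\,L.$$

Now give the nodes of X weight zero. For every set I of cores, compute a cheapest connected subgraph containing them. The Dreyfus–Wagner dynamic program [DW] does this for all I in time 3^q times a polynomial. Node weights are handled by charging each arc the weight of its head.

By a second dynamic program over subsets, find a cheapest partition of the cores into groups whose unions are inactive. Add the corresponding subgraphs to X. The terminals of each resulting component come from whole groups and from inactive components of G[X]. By (5), the result is feasible.

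Let O be an optimal solution. By heredity, all components of G[X∪O] are inactive. By (5), they partition the cores into groups with inactive unions. They connect these groups at total remaining cost at most w(O). So the completion costs at most OPT. ∎

### 5.2 Prize collecting

In prize-collecting Steiner forest, demand pair i may be left disconnected at a penalty π_i≥0. Let k be the number of distinct endpoints.

**Corollary 9.** Prize-collecting node-weighted Steiner forest has a polynomial-time (ln k+3)-approximation.

*Proof.* We use standard threshold rounding. Attach a pendant node of weight zero to each endpoint and move its demands there. Minimize Σw(v)x_v+Σπ_i z_i subject to x,z≥0 and

$$x(N(S))+z_i\ge1\quad\text{whenever }S\text{ separates pair }i.$$

We may fix x=1 on the terminals. The constraints can then be separated by minimum node cuts, so this relaxation is solvable in polynomial time.

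Put α=ln k+2. Pay the penalty of every pair with z_i≥1/(α+1). This costs at most (α+1)Σπ_i z_i.

The vector (1+1/α)x is feasible for the cut LP of the remaining pairs. By Theorem 1, we can connect them at cost at most (α+1)Σw(v)x_v. ∎

### 5.3 The integrality gap

**Corollary 10.** The worst-case integrality gap of the cut LP is (1+o(1)) ln k, for Steiner tree as well as for general proper functions.

*Proof.* Theorem 1 gives the upper bound. The lower bound is the standard random set cover instance.

Fix 0<p<1/2. Take N elements and N sets of unit weight, with each membership present independently with probability p. With probability tending to 1, every element lies in at least (1−p)pN sets. There is then a fractional cover of value 1/((1−p)p).

Let ℓ=⌊(1−p)²(ln N)/p⌋. Since −ln(1−p)≤p/(1−p), we have (1−p)^ℓ≥N^{p−1}. So ℓ fixed sets cover all elements with probability at most exp(−N^p). By a union bound over at most N^ℓ choices, with probability tending to 1 no ℓ sets form a cover. The gap is then at least (1−p)³ ln N.

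Apply the reduction of Section 1.2, with k=N+1. A fractional cover, extended by x=1 on the terminals, supports a unit flow from the root to each element under node capacities x. It is therefore feasible for the cut LP. Since p can be arbitrarily small, the claim follows. ∎
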